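\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\e}{\epsilon}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\sw}{\operatorname{sw}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Switchings of Generic Time-Optimal Trajectories]
{Switchings of Time-Optimal Trajectories of Generic Control-Affine Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider control-affine systems with one bounded input. For a generic system in dimension three, we show that time-optimal trajectories have finitely many switchings, with a locally uniform bound. The dimension is sharp: from dimension four on, there is an open set of systems which have a time-optimal trajectory with infinitely many switchings. This answers the questions on generic systems in the first of Agrachev's open problems. We also bound the switchings of minimizers of optimal control costs on surfaces.
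\end{abstract}

\maketitle

\section{Introduction}

A central aim of geometric control theory is to read the regularity of an optimal control problem from a few Lie brackets. For the optimal cost of a control-affine system, a result of this kind is due to Agrachev and Lee \cite{AgLe}. Under growth and convexity assumptions on the Lagrangian, they showed that the cost is continuous if the control vector fields are $3$-generating, and that $4$-generating is not enough. From this they derived a weak KAM theorem.

To describe an optimal synthesis one also needs regularity of the minimizers. This is the question treated here, in its classical setting. Let $f$ and $g$ be smooth vector fields on a manifold $M$ of dimension $n$, and consider the system
\begin{equation}\label{system}
\dot q(t)=F_{u(t)}(q(t)),\qquad F_u:=f+ug,\qquad |u(t)|\leq 1,
\end{equation}
with measurable controls. A trajectory $q:[0,T]\to M$ is time-optimal if no trajectory goes from $q(0)$ to $q(T)$ in a shorter time. A \emph{switching} is a time in $(0,T)$ in no neighborhood of which $q(\cdot)$ is smooth. Let $\sw(q)$ be the least $k\leq\infty$ such that all time-optimal trajectories contained in some neighborhood of the point $q$ have at most $k$ switchings.

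Fuller's example \cite{Fu} shows that switchings can accumulate when $n=3$. But this example is very degenerate, and it is a long-standing problem to decide what happens for a generic pair $(f,g)$. It is Problem I.A in Agrachev's list \cite{Ag}, where it consists of two questions.
\begin{enumerate}
\item Let $n=3$ and let $(f,g)$ be generic. Is $\sw(q)$ finite at every point? Does each time-optimal trajectory at least have finitely many switchings?
\item In higher dimensions, are there time-optimal trajectories with accumulating switchings which no small perturbation of $(f,g)$ removes?
\end{enumerate}

Generic planar systems are well understood, and their switchings do not accumulate (see \cite{Su1,BoPi}). For generic systems in dimension three, $\sw$ is known to be finite outside a stratified set of dimension two by the work of Sussmann and Sch\"attler \cite{Su2,Sc}, and outside one of dimension one by the work of Agrachev and Sigalotti \cite{AgSi}. Further cases are treated in \cite{Si}. In every dimension, Boarotto and Sigalotti \cite{BoSi} proved that generically the switchings form at worst finitely iterated accumulations. In the other direction, Kupka \cite{Ku} and Zelikin and Borisov \cite{ZeBo} found extremals with accumulating switchings which survive perturbations. As pointed out in \cite{Ag}, it was not known whether these extremals are optimal.

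We answer both questions, and the two answers together determine the dimension in which the behavior changes.

\begin{thm}\label{three}
There is an absolute constant $N$ with the following property. If $\dim M=3$, then every pair $(f,g)$ in an open and dense set for the Whitney $C^\infty$ topology satisfies:
\begin{enumerate}
\item for each compact set $K\subset M$ there is $\tau>0$ such that a time-optimal trajectory contained in $K$ has at most $N$ switchings in any time interval of length $\tau$;
\item $\sw(q)<\infty$ for every $q$ in $M$.
\end{enumerate}
In particular, every time-optimal trajectory has finitely many switchings.
\end{thm}

\begin{thm}\label{four}
If $\dim M\geq 4$, then there is a nonempty $C^6$-open set of pairs $(f,g)$ for each of which some trajectory has infinitely many switchings and is the unique time-optimal trajectory between its endpoints. If $\dim M\geq 8$, the set can be chosen so that such a trajectory starts from every point of a nonempty open subset of $M$.
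\end{thm}

To explain where the number four comes from, we introduce the notation used in the whole paper. For a vector field $X$, let $h_X(\lambda)=\langle\lambda,X\rangle$ and let $\vec X$ be the Hamiltonian vector field of $h_X$ on $T^*M$. In coordinates $\lambda=(q,p)$ it is given by $\dot q=X(q)$, $\dot p=-p\,DX(q)$, and it acts on functions by $\vec Xh_Y=h_{[X,Y]}$. Apart from $f$ itself, the brackets of length at most four give seven functions:
\begin{equation}\label{seven}
\begin{gathered}
\phi=h_g,\qquad \psi=\vec f\phi,\qquad a=\vec f\psi,\qquad b=\vec g\psi,\\
\gamma_0=\vec fa,\qquad \gamma_1=\vec ga=\vec fb,\qquad \gamma_2=\vec gb.
\end{gathered}
\end{equation}
A \emph{lift} of a trajectory is a nonzero solution of $\dot\lambda=\vec F_{u(t)}(\lambda)$ which projects to it. Along a lift,
\begin{equation}\label{chain}
\dot\phi=\psi,\qquad \dot\psi=a+ub,\qquad \dot a=\gamma_0+u\gamma_1,\qquad \dot b=\gamma_1+u\gamma_2 .
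\end{equation}
The lift is an \emph{extremal} if $u\phi=|\phi|$ almost everywhere. The switchings in \cite{Ku,ZeBo} accumulate at common zeros of the functions (\ref{seven}). The unit cotangent bundle has dimension $2n-1$, so such zeros can be transversal as soon as $n\geq 4$. We show that an open class of these zeros produces optimal trajectories. We also show that no degeneracy which is present generically for $n=3$ can do so. The tool for this is a second order condition which involves one bang arc at a time and has the same form at all scales.

Section 2 contains the example which proves Theorem \ref{four}. The second order condition is derived in Section 3. In Section 4 it is used to bound the number of switchings, in any dimension, under explicit conditions on the brackets (Theorem \ref{general}). Theorem \ref{three} is deduced in Section 5. Section 6 gives an application to the costs and calibrated curves of weak KAM theory.

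\section{Example}

Let $n\geq 4$. We use coordinates $(x,y,z,w_1,\dots,w_{n-3})$ in a chart of $M$ which contains the closed unit ball. We write $\partial_i=\partial_{w_i}$, and terms containing $\partial_i$ with $i>n-3$ are to be omitted. Let $g^0=\partial_x$ and
\[
f^0=x\partial_y+\Big(1-\frac{y^2+w_1^2}{2}\Big)\partial_z+\frac{x^2}{2}\partial_1+\frac{x^3}{6}\partial_2+w_1\partial_3+y\partial_4+w_4\partial_5 .
\]
Without the variables $w_i$, this is Fuller's system. The vector fields which correspond to the functions (\ref{seven}) are, in the same order,
\begin{equation}\label{fields}
\begin{gathered}
\partial_x,\quad -\partial_y-x\partial_1-\tfrac{x^2}{2}\partial_2,\quad -(y+xw_1)\partial_z+x\partial_3+\partial_4,\quad -\partial_1-x\partial_2,\\
-\big(x+\tfrac{x^3}{2}\big)\partial_z-\partial_5,\quad -w_1\partial_z+\partial_3,\quad -\partial_2 .
\end{gathered}
\end{equation}
So all seven functions vanish at the covector $\lambda^0=(0,dz)$. At this covector $\vec g\gamma_0=-1$, and the other five derivatives $\vec f\gamma_i$, $\vec g\gamma_i$ are zero.

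\begin{prop}\label{chatter}
Let $\e>0$ be small enough. Assume that $(f,g)$ is $\e$-close to $(f^0,g^0)$ in $C^6$ on the unit ball, and that its functions (\ref{seven}) vanish at a covector $\lambda_0$ which is $\e$-close to $\lambda^0$. Then there is a trajectory starting at the base point of $\lambda_0$ which has infinitely many switchings and is the unique time-optimal trajectory between its endpoints.
\end{prop}

In this section, the positive constants $c$, $C$ and those implied by $O(\cdot)$ do not depend on $\e$. We first make a translation, rectify $g$, and apply a linear map which fixes $\partial_x$. After these changes of coordinates, all $O(\e)$-close to the identity, $\lambda_0$ is based at the origin and
\begin{equation}\label{normal}
g=\partial_x,\qquad \partial_xf(0)=\partial_y,\qquad \|f-f^0\|_{C^4}+|\lambda_0-\lambda^0|=O(\e)
\end{equation}
on the ball of radius $1/2$. For times $t=O(\e)$, any lift starting at $\lambda_0$ stays $O(\e)$-close to $\lambda^0$. Hence $\dot\gamma_1,\dot\gamma_2=O(\e)$, and (\ref{chain}) gives
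\begin{gather}
\gamma_1,\gamma_2=O(\e t),\qquad b=O(\e t^2),\label{small}\\
\dot\phi=\psi,\quad\dot\psi=a+O(\e t^2),\quad\dot a=\gamma_0+O(\e t),\quad\dot\gamma_0=-u+O(\e).\label{fuller}
\end{gather}

The next lemma constructs an extremal of the kind found in \cite{Ku,ZeBo}, together with the lower bound on $|\phi|$ that we need.

\begin{lem}\label{extremal}
There is an extremal on $[0,\e]$ starting at $\lambda_0$ and a set $S=\{t_0>t_1>\cdots\}$, with $t_0\geq\e$ and $3/2\leq t_k/t_{k+1}\leq 14$, such that the control $u_*$ is alternately $1$ and $-1$ between consecutive points of $S$, and
\begin{equation}\label{lower}
|\phi(t)|\geq c\,t^3\dist(t,S).
\end{equation}
\end{lem}

\begin{proof}
Consider a lift starting at $\lambda_0$ and let $\sigma=\pm1$. We say that a time $s>0$ has type $\sigma$ if the numbers
\[
p_0=\sigma\phi(s)/s^4,\quad p_1=\sigma\psi(s)/s^3,\quad p_2=\sigma a(s)/s^2,\quad p_3=\sigma\gamma_0(s)/s
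\]
satisfy $p_0\geq0$, $p_1\geq 1/200$, $p_2\geq0$ and $p_3\geq1/4$. By (\ref{fuller}), they are at most $2$.

Suppose that $s\leq\e$ has type $\sigma$, and continue the lift with the control $u=\sigma$. Put $t=s(1+\theta)$ with $0\leq\theta\leq13$. By (\ref{fuller}), the functions $\sigma\phi/s^4$, $\sigma\psi/s^3$, $\sigma a/s^2$, $\sigma\gamma_0/s$ differ by $O(\e)$ from $P,P',P'',P'''$, where
\[
P(\theta)=p_0+p_1\theta+p_2\frac{\theta^2}{2}+p_3\frac{\theta^3}{6}-\frac{\theta^4}{24}.
\]
This polynomial has exactly one positive root $\ell$, and $1\leq 4p_3\leq\ell<12$. The numbers $\alpha_j=24p_j\ell^{j-4}/j!$ are nonnegative with sum $1$. Expressing the derivatives of $P$ at $\ell$ through them, and using $\ell\geq(1+\ell)/2$, we get
\[
-P'(\ell)\geq\frac{\ell^3}{24}\geq\frac{(1+\ell)^3}{192},\quad -P''(\ell)\geq\frac{\ell^2}{4},\quad -P'''(\ell)\geq\frac{3\ell}{4}\geq\frac{3(1+\ell)}{8}.
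\]
These inequalities are strictly stronger than those required for type $-\sigma$, and the coefficients $p_j$ range over a compact set. Therefore, for small $\e$, the first zero $s'$ of $\phi$ after $s$ has type $-\sigma$ and satisfies $3/2\leq s'/s\leq14$. Moreover, $\sigma\phi(t)\geq cs^3\min\{t-s,s'-t\}$ on $[s,s']$.

Now take $u=-1$ on a short interval $[0,\rho]$. By (\ref{fuller}), the time $\rho$ has type $1$. We repeat the above step until the time exceeds $\e$. The resulting lift satisfies $u\phi=|\phi|$ on $[\rho,\e]$. As $\rho\to0$ along a subsequence, the switching times converge, the controls converge in $L^1$, and the lifts converge uniformly. The limit is the required extremal.
\end{proof}

\begin{proof}[Proof of Proposition \ref{chatter}]
Let $(q_*(t),p(t))$ be the extremal of Lemma \ref{extremal}. Since $g\neq0$, all points of $S\cap(0,\e)$ are switchings. Let $q(\cdot)$ be a trajectory with control $u$ such that $q(0)=0$ and $q(T)=q_*(\e)$ for some $T\leq\e$. We have to show that $T=\e$ and $u=u_*$.

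Write $\delta=q-q_*=(\xi,\eta,\zeta)$, where $\xi$ and $\eta$ are the $x$ and $y$ components and $\zeta$ collects the others. Let $R=t|\xi|+|\eta|+|\zeta|$. By (\ref{normal}),
\begin{equation}\label{differences}
\dot\xi=u-u_*+O(|\delta|),\qquad\dot\eta=\xi+O(R),\qquad\dot\zeta=O(R).
\end{equation}
In particular, $\xi=O(t)$ and $\eta,\zeta=O(t^2)$. We claim that
\begin{equation}\label{coercive}
\int_0^T\Big(R^2+\frac{|\zeta|^2}{t^2}\Big)dt\leq C\mathcal I,\qquad\mathcal I:=\int_0^T\big(|\phi||u-u_*|+\eta^2\big)dt .
\end{equation}

Let $I=[\ell,2\ell]$, where $\ell=2^{-k}T$ and $k\geq1$, and let $m=\int_I|u-u_*|$. The points of $I$ within distance $r$ of $S$ form a set of measure at most $Cr$. Since $|u-u_*|\leq2$, at least half of the integral $m$ comes from points at distance at least $cm$ from $S$. So (\ref{lower}) gives
\[
\ell^3m^2\leq C\int_I|\phi||u-u_*| .
\]
The first equation in (\ref{differences}) bounds the oscillation of $\xi$ on $I$. To bound an average of $\xi$, we integrate the second equation against a bump function $\chi$ on $I$ with $\int\chi=1$, $0\leq\chi\leq C/\ell$ and $|\dot\chi|\leq C/\ell^2$. Together they give
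\[
\max_I|\xi|\leq m+C\ell\max_I|\xi|+\frac{C}{\ell^2}\int_I(|\eta|+|\zeta|).
\]
We absorb the second term and obtain $\int_It^2\xi^2\leq C\ell^3m^2+C\int_I(\eta^2+|\zeta|^2)$. Summation over $k$ yields $\int R^2\leq C\mathcal I+C\int|\zeta|^2$. By Hardy's inequality and the third equation in (\ref{differences}), $\int|\zeta|^2/t^2\leq C\int R^2$. In particular, $\int|\zeta|^2\leq C\e^2\int R^2$, and (\ref{coercive}) follows.

Next, the equation for $p$, the identity $u_*\phi=|\phi|$ and Taylor's formula give
\begin{equation}\label{pairing}
\frac{d}{dt}\langle p,\delta\rangle=-|\phi||u-u_*|+\frac12H(\delta,\delta),
\end{equation}
where $H$ is the Hessian of the function $\langle p(t),f(\cdot)\rangle$ at a point between $q_*(t)$ and $q(t)$. This function is $O(\e)$-close in $C^4$ to $1-(y^2+w_1^2)/2$. Hence $H=-dy^2-dw_1^2+O(\e)$. Two entries of $H$ satisfy better estimates.

At $q_*(t)$ we have $\langle p,f_{xx}\rangle=-b$ and $\langle p,f_{xxx}\rangle=-\gamma_2$. So (\ref{small}) gives
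\[
H_{xx}=O(\e t^2)+O(\e t)|\xi|+O(\e)(\xi^2+|\eta|+|\zeta|)=O(\e t^2).
\]
Since $f^0_{xy}\equiv0$, the field $f_{xy}$ is $O(\e)$ in $C^1$. So $H_{xy}=\beta+O(\e t)$, where $\beta=\langle p(0),f_{xy}(0)\rangle=O(\e)$. Finally, $\beta\xi\eta=\beta\eta\dot\eta+O(\e R^2)$ and $|\xi||\zeta|\leq R|\zeta|/t$. Therefore,
\[
\frac12H(\delta,\delta)\leq-\frac12\eta^2+\beta\eta\dot\eta+C\e\Big(R^2+\frac{|\zeta|^2}{t^2}\Big).
\]
We integrate (\ref{pairing}) and use (\ref{coercive}). For small $\e$, this gives
\[
\langle p(T),\delta(T)\rangle-\frac\beta2\eta(T)^2\leq-\frac14\mathcal I .
\]
On the other hand, $\delta(T)=\int_T^\e\dot q_*\,dt$ and $\langle p(T),\dot q_*\rangle=1+O(\e)$. So the left hand side is at least $(\e-T)/2$. It follows that $T=\e$ and $\mathcal I=0$. Since $\phi\neq0$ almost everywhere, $u=u_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
Let $f^\mu=f^0-\frac\mu6zx^3\partial_z$, where $\mu>0$ is so small that $f^\mu$ is $\e/2$-close to $f^0$. Consider the functions (\ref{seven}) of the pair $(f^\mu,g^0)$ on the seven-dimensional submanifold given by $p_z=1$ and $w_i=p_{w_i}=0$ for $i\geq2$. They vanish at $\lambda^0$, and their linear parts there are
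\[
p_x,\quad-p_y,\quad-y,\quad-p_{w_1},\quad-x,\quad\mu x-w_1,\quad\mu z .
\]
These are linearly independent. By the implicit function theorem, for every pair which is close enough to $(f^\mu,g^0)$ in $C^6$, the seven functions have a common zero near $\lambda^0$. So Proposition \ref{chatter} applies.

If $n\geq8$, the vector fields (\ref{fields}) are linearly independent at the origin. Hence, for all pairs near $(f^0,g^0)$ and all points near the origin, the seven brackets are annihilated by a covector near $dz$. Proposition \ref{chatter} then applies at each of these points.
\end{proof}

\section{A Second Order Condition}

Let $\mathcal R(q_0)\subset\Real\times M$ be the set of pairs $(t,q)$ such that $q$ is reached from $q_0$ in time $t$. We call $q:[0,T]\to M$ a \emph{boundary trajectory} if $(T,q(T))$ is not an interior point of $\mathcal R(q(0))$. Time-optimal trajectories are boundary trajectories. Since flows are local diffeomorphisms, the restriction of a boundary trajectory to a subinterval is again one.

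From now on $\sigma$ denotes a sign $\pm1$. We put
\[
v_\sigma=\frac{1+\sigma u}{2},\qquad a_\kappa=a+\kappa b=\vec F_\kappa\psi\quad(\kappa\in\Real),
\]
so that $F_u=v_1F_1+v_{-1}F_{-1}$.

\begin{prop}\label{second}
For each compact set $K\subset M$ there is a constant $C$ such that every boundary trajectory in $K$ has an extremal lift $\lambda(\cdot)$ with the following property. Let $[t_0,t_0+\tau]\subset[0,T]$ with $\tau\leq1$. Let $J_1,\dots,J_{2n+2}$ be disjoint compact subintervals of it, of positive length, whose endpoints lie in the support of the measure $v_{-\sigma}\,dt$. Then, for at least one $i$,
\[
\sigma\int_{J_i}v_\sigma a_{-\sigma}\,dt\leq C\tau|\lambda(t_0)|\,|J_i|^2 .
\]
\end{prop}

The use of the index of the second variation to limit switchings goes back to Agrachev and Gamkrelidze \cite{AgGa}. The first half of the proof is a penalization argument for multipliers of bounded index, in the manner of \cite{Ar}. It allows us to assume nothing about the control or about uniqueness of the lift.

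\begin{proof}
For $\omega=(\omega_1,\omega_{-1})$ in $L^\infty([0,T],\Real^2)$, let
\[
E(\omega)=\Big(\int_0^T(\omega_1+\omega_{-1})\,dt,\ q_\omega(T)\Big),
\]
where $\dot q_\omega=\omega_1F_1+\omega_{-1}F_{-1}$ and $q_\omega(0)=q(0)$. This map is defined and smooth in an $L^1$-neighborhood of $v=(v_1,v_{-1})$. We use a chart at $q(T)$ to regard it as a map into $\Real^{n+1}$. If $\omega\geq0$ is uniformly close to $v$, then a change of time shows that $E(\omega)\in\mathcal R(q(0))$.

Let $\mathcal W$ be the space of pairs $(v_1w_1,v_{-1}w_{-1})$ with $w_{\pm1}\in L^\infty$. We claim that there is a unit covector $\Lambda=(-\nu,\lambda_T)$ such that
\begin{enumerate}
\item $\Lambda DE(v)$ vanishes on $\mathcal W$ and is nonpositive on all $\omega\geq0$;
\item $\Lambda D^2E(v)$ is not positive definite on any subspace of $\mathcal W$ of dimension $n+2$.
\end{enumerate}
This is a family of closed conditions on a point of a sphere, so it is enough to satisfy finitely many of them. Fix a finite-dimensional subspace $W\subset\mathcal W$ with a Euclidean norm, and fix $\omega^1,\dots,\omega^k\geq0$. Consider
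\[
\hat E(z)=E\Big(v+w+\sum\theta_i\omega^i\Big),\qquad z=(w,\theta),
\]
on a small compact neighborhood of $0$ in $W\times[0,\infty)^k$. Its values lie in $\mathcal R(q(0))$. Choose points $y_j\to E(v)$ outside $\mathcal R(q(0))$, and let $z_j$ minimize $|\hat E(z)-y_j|+|z|^4$. Then $z_j\to0$. Let $\Lambda_j$ be the unit vector in the direction of $y_j-\hat E(z_j)\neq0$. Up to errors which tend to zero, the following hold at the minimum. The form $\Lambda_jD\hat E(z_j)$ vanishes on $W$ and is nonpositive on each $\partial_{\theta_i}$. The form $\Lambda_jD^2\hat E(z_j)$ is nonpositive on $W\cap\ker D\hat E(z_j)$, which has codimension at most $n+1$ in $W$. A limit point of the $\Lambda_j$ therefore satisfies the chosen conditions, and the claim follows.

Let $\lambda(\cdot)$ solve $\dot\lambda=\vec F_{u(t)}(\lambda)$ with $\lambda(T)=\lambda_T$. Condition (1) says that $h_f+\sigma\phi\leq\nu$ for both signs, with equality almost everywhere on $\{v_\sigma>0\}$. Hence $u\phi=|\phi|$. Also $\lambda\neq0$, since otherwise $\nu=0$ as well.

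Now let $J_i=[s_i,t_i]$ be as in the statement. Since $s_i$ and $t_i$ lie in the support of $v_{-\sigma}dt$, there are probability densities which are bounded multiples of $v_{-\sigma}$ and are supported arbitrarily close to these points. Let $w^i\in\mathcal W$ have zero $\sigma$-component, and let its other component be such a density at $s_i$ minus such a density at $t_i$. The map $\alpha\mapsto E(v+\sum\alpha_iw^i)$ has constant first component. As the supports shrink, its second component converges in $C^2$ near $0\in\Real^{2n+2}$ to a map $\mathcal E$. The point $\mathcal E(\alpha)$ is obtained from the given trajectory by inserting the flow $e^{\alpha_iF_{-\sigma}}$ at time $s_i$ and its inverse at time $t_i$.

By (2), the form $\lambda_TD^2\mathcal E(0)$ is not positive definite on any subspace of dimension $n+2$. The kernel of $D\mathcal E(0)$ has at least this dimension. So it contains a vector $\alpha\neq0$ with
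\begin{equation}\label{nonpositive}
\lambda_TD^2\mathcal E(0)(\alpha,\alpha)\leq0 .
\end{equation}

The two inserted flows conjugate the motion on $J_i$. Since $[F_{-\sigma},F_\sigma]=2\sigma[f,g]$, the point $\mathcal E(r\alpha)$ is obtained by replacing $F_{u(t)}$ on $J_i$ with
\[
(e^{r\alpha_iF_{-\sigma}})^*F_{u(t)}=F_{u(t)}+2\sigma v_\sigma\Big(r\alpha_i[f,g]+\frac{r^2\alpha_i^2}{2}[F_{-\sigma},[f,g]]\Big)+O(r^3).
\]
We pull this perturbation back by the flow $P_t$ of $F_{u(t)}$ from time $t_0$, as in \cite[Chapter 2]{AgSa} or \cite[Lemma 3.1]{AgLe}. Let $Y_t=P_t^*[f,g]$, and let $e(t)$ be equal to $2\sigma v_\sigma(t)\alpha_i$ on $J_i$ and to zero elsewhere. The field $\bar Y=\int e(t)Y_t\,dt$ vanishes at $q(t_0)$, because $\alpha$ is in the kernel. As differential operators,
\[
2\iint_{s<t}e(s)e(t)Y_sY_t=\bar Y^2+\iint_{s<t}e(s)e(t)[Y_s,Y_t].
\]
So the second order expansion of the flow shows that the left hand side of (\ref{nonpositive}) equals
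\[
2\sigma\sum_i\alpha_i^2\int_{J_i}v_\sigma a_{-\sigma}\,dt+\iint_{s<t}e(s)e(t)\langle\lambda(t_0),[Y_s,Y_t]\rangle\,ds\,dt .
\]
We have $[Y_s,Y_t]=[Y_s,Y_t-Y_s]=O(\tau)$ at $q(t_0)$, uniformly for trajectories in $K$. By the Cauchy--Schwarz inequality, the double integral is at most $C\tau|\lambda(t_0)|\sum\alpha_i^2|J_i|^2$ in absolute value. The result now follows from (\ref{nonpositive}).
\end{proof}

\section{Bound on the Number of Switchings}

For real numbers $u$ and $\kappa$, consider the functions
\[
B(u,\kappa)=\gamma_0+(u+\kappa)\gamma_1+u\kappa\gamma_2,\qquad Q(\kappa)=B(\kappa,\kappa)
\]
on $T^*M$. Along a lift, $\dot a_\kappa=B(u,\kappa)$. Also $\vec F_\kappa^2\phi=a_\kappa$ and $\vec F_\kappa^3\phi=Q(\kappa)$. At a given covector, we call $\kappa$ a multiple root of $Q$ if $Q(\kappa)=Q'(\kappa)=0$. This is the same as $B(\cdot,\kappa)\equiv0$.

We call a covector \emph{nondegenerate} if the following conditions hold at it.
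\begin{enumerate}
\item[(N1)] For each $\sigma$, one of the functions $\vec F_\sigma^k\phi$, $0\leq k\leq5$, is nonzero.
\item[(N2)] If $\phi=\psi=a=b=0$, then neither $1$ nor $-1$ is a multiple root of $Q$. Moreover, in this case $\vec F_\kappa^4\phi\neq0$ whenever $\kappa=\pm1$ is a root of $Q$ or $\kappa\in(-1,1)$ is a multiple root of $Q$.
\end{enumerate}

\begin{thm}\label{general}
There is a number $N(n)$ with the following property. Let $K\subset M$ be compact, and assume that all nonzero covectors over $K$ are nondegenerate. Then there is $\tau>0$ such that every boundary trajectory in $K$ of duration $T\leq\tau$ has at most $N(n)$ switchings.
\end{thm}

We take the lift given by Proposition \ref{second}, with $|\lambda(0)|=1$. The unit covectors over $K$ form a compact set. So it is enough to fix a nondegenerate covector $\lambda_*$ and to prove the bound when $T$ is small and the lift stays in a small neighborhood $U$ of $\lambda_*$. Below, the positive constants $c$ and $C$ stay fixed as $U$ and $T$ shrink, while $o(1)$ tends to zero uniformly. By ``boundedly many'' we mean a number bounded in terms of $n$ only.

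If $\phi$ or $\psi$ is nonzero at $\lambda_*$, then $\phi(t)$ has at most one zero and there is at most one switching. So we assume that $\phi=\psi=0$ at $\lambda_*$.

A \emph{$\sigma$-arc} is a maximal closed interval of positive length on which $u=\sigma$ almost everywhere. Distinct $\sigma$-arcs are disjoint. On a $\sigma$-arc we have $\sigma\phi\geq0$ and $\phi^{(k)}=\vec F_\sigma^k\phi$. An arc is \emph{interior} if it contains neither $0$ nor $T$. At the endpoints of an interior $\sigma$-arc $J=[s,t]$, the function $\phi$ vanishes. Hence $\sigma\psi(s)\geq0\geq\sigma\psi(t)$ and
\begin{equation}\label{own}
\sigma\int_Ja_\sigma=-|\psi(s)|-|\psi(t)|\leq0 .
\end{equation}
Since $\int_J\psi=0$, the error formula for the trapezoid rule gives
\begin{equation}\label{trapezoid}
\psi(s)+\psi(t)=\frac{|J|^2}{6}Q(\sigma),
\end{equation}
where $Q(\sigma)$ is evaluated at some time in $J$.

We call an interior $\sigma$-arc $J$ \emph{stable} if
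\begin{equation}\label{stable}
\sigma\int_Ja_{-\sigma}\leq CT|J|^2,
\end{equation}
with the constant of Proposition \ref{second}. By maximality, the endpoints of an interior $\sigma$-arc lie in the support of $v_{-\sigma}dt$. So all but at most $4n+4$ arcs are interior and stable. For $|\kappa|\leq1$, the function $a_\kappa$ is a convex combination of $a_\sigma$ and $a_{-\sigma}$. Therefore a stable $\sigma$-arc satisfies
\begin{equation}\label{key}
\sigma\int_Ja_\kappa\leq-\frac{1+\sigma\kappa}{2}\big(|\psi(s)|+|\psi(t)|\big)+o(1)|J|^2 .
\end{equation}

A \emph{crossing} is a time in $(0,T)$ at which $\phi=0$ and $\psi\neq0$. It is the common endpoint of two arcs of opposite signs.

\begin{lem}\label{crossings}
There are boundedly many crossings.
\end{lem}

\begin{proof}
We first check that one of the following holds at $\lambda_*$.
\begin{enumerate}
\item $(a,b)\neq(0,0)$.
\item $B(1,\kappa)B(-1,\kappa)>0$ for some $\kappa\in[-1,1]$.
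\item $Q$ has a multiple root $\kappa\in(-1,1)$, and $Q(\pm1)\neq0$.
\item $B(1,-1)=0$ and $Q(1)Q(-1)<0$.
\end{enumerate}
Suppose that (1) and (2) fail, so that (N2) applies. If $B(1,-1)=0$, then $Q(\pm1)\neq0$, because $\pm1$ are not multiple roots. Also $Q(1)Q(-1)=4B(1,0)B(-1,0)\leq0$. This is (4). Suppose instead that $B(1,-1)\neq0$, say it is positive. The affine function $B(1,\cdot)$ is positive at $-1$, and $B(-1,\cdot)$ is positive at $1$. On $[-1,1]$ they are never both positive and never both negative. So they have a common zero in $(-1,1)$. Since $Q\not\equiv0$, this is (3).

In the first three cases it is enough to count the crossings at which both adjacent arcs are stable. Let $t_0$ be such a crossing.

\emph{Case} (1). Choose $\kappa\in[-1,1]$ and $\sigma$ such that $\sigma a_\kappa\geq c$ on $U$. By (\ref{key}) there is no stable $\sigma$-arc, so $t_0$ does not exist.

\emph{Case} (2). The function $a_\kappa(t)$ is monotone, with $|\dot a_\kappa|\geq c$. Suppose that it has a constant sign $\sigma$ on the two arcs adjacent to $t_0$. Then the $\sigma$-arc $J$ among them satisfies $\sigma\int_Ja_\kappa\geq c|J|^2/2$, contrary to (\ref{key}). So one of the two arcs contains the only zero of $a_\kappa$. This leaves at most three choices of $t_0$.

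\emph{Case} (3). Here $\dot a_\kappa=o(1)$. Choose $\sigma$ such that $\sigma a_\kappa(t_0)\geq0$, and let $J$ be the $\sigma$-arc adjacent to $t_0$. Then $\sigma\int_Ja_\kappa\geq-o(1)|J|^2$. But (\ref{trapezoid}) and (\ref{key}) give $\sigma\int_Ja_\kappa\leq-c|J|^2$. So $t_0$ does not exist.

\emph{Case} (4). Reversing time and changing the signs of $\psi$ and of the $\gamma_i$ preserves (\ref{chain}) and (\ref{stable}). So we may assume that $\sigma Q(\sigma)\leq-c$ on $U$ for both signs. By (\ref{trapezoid}), every interior arc then ends at a crossing, and is followed immediately by another arc. It is therefore enough to show that three consecutive arcs cannot all be stable.

Let $J_1,J_2,J_3$ be three such arcs, with signs $\sigma,-\sigma,\sigma$ and lengths $\ell_1,\ell_2,\ell_3$. Write $J_2=[t_1,t_2]$. On $J_1$, the function $\sigma a_\sigma$ has nonpositive mean by (\ref{own}), and its derivative is at most $-c$. On $J_2$, its mean is at least $-o(1)\ell_2$ by (\ref{stable}), and its derivative is $\sigma B(1,-1)=o(1)$. Hence
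\[
-o(1)\ell_2\leq\sigma a_\sigma(t_1)\leq-c\ell_1/2 .
\]
It follows that $\ell_1\leq o(1)\ell_2$ and $\sigma a_\sigma(t_2)\leq C\ell_2$. The same argument for $J_2$ and $J_3$ gives $\ell_2\leq o(1)\ell_3$.

By (\ref{stable}), the mean of the Lipschitz function $\sigma a_{-\sigma}$ on $J_1$ is at most $o(1)\ell_1$. So $\sigma\dot\psi=\sigma a_{-\sigma}\leq C\ell_2$ on $J_2$. Since $\sigma\psi(t_1)\leq0$, we get $\sigma\psi(t_2)\leq C\ell_2^2$. Taylor's formula on $J_3$ now gives
\[
0=\sigma\phi(t_2+\ell_3)\leq C\ell_2^2\ell_3+C\ell_2\ell_3^2-c\ell_3^3/6 .
\]
This contradicts $\ell_2\leq o(1)\ell_3$.
\end{proof}

\begin{lem}\label{arcs}
There are boundedly many arcs.
\end{lem}

\begin{proof}
By Lemma \ref{crossings}, it remains to count the interior arcs with $\psi=0$ at both endpoints. We call them \emph{tangent}. On a tangent $\sigma$-arc, $\phi$ has a double zero at each end. So $a_\sigma=\ddot\phi$ has at least two zeros inside it. Fix $\sigma$. We may assume that $a_\sigma(\lambda_*)=0$.

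Suppose first that $b(\lambda_*)=0$, so that (N2) applies. For a constant $k$, let $m=Q(\sigma)+ka_\sigma$. By Rolle's theorem for $e^{kt}a_\sigma$, this function has a zero in every tangent $\sigma$-arc. If $Q(\sigma)\neq0$ at $\lambda_*$, there is no such arc. Otherwise, at $\lambda_*$,
\[
\vec F_\sigma m=\vec F_\sigma^4\phi\neq0,\qquad\vec F_{-\sigma}m=\vec F_{-\sigma}Q(\sigma)+kB(1,-1).
\]
Here $B(1,-1)\neq0$, since $\sigma$ is not a multiple root. Choose $k$ so that these two derivatives are equal. Then $m(t)$ is strictly monotone, whatever the control is. So there is at most one tangent $\sigma$-arc.

Suppose now that $b(\lambda_*)\neq0$. Then $a_{-\sigma}(\lambda_*)\neq0$. So no $(-\sigma)$-arc is tangent, and there are boundedly many $(-\sigma)$-arcs. Let $I$ be the closure of a component of their complement. On $I$ we have $\sigma\phi\geq0$. Where $\phi\neq0$, the control is $\sigma$. Almost everywhere on $\{\phi=0\}$ we have $a+ub=0$, that is, $u-\sigma=-a_\sigma/b$. So the functions $e_j=\vec F_\sigma^ja_\sigma$ satisfy
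\[
\dot e_j=e_{j+1}+\theta_j(t)e_0\quad\text{on }I,\qquad j=0,1,2,
\]
with measurable coefficients $|\theta_j|\leq C$. Let $r$ be the solution of $\dot r=r^2-\theta_0r-\theta_1$ which vanishes at the left end of $I$. It exists on $I$, and $r=o(1)$. With $\tilde e=e_1+re_0$, we get
\[
\dot e_0=\tilde e+(\theta_0-r)e_0,\qquad\dot{\tilde e}=e_2+r\tilde e,\qquad\dot e_2=e_3+o(1).
\]
Using integrating factors, we see that $\tilde e$ vanishes strictly between any two zeros of $e_0$, and $e_2$ vanishes strictly between any two zeros of $\tilde e$. By (N1), one of $e_1,e_2,e_3$ is nonzero at $\lambda_*$. So either $\tilde e$ has no zero, or $e_2$ has at most one. In both cases $e_0=a_\sigma$ has at most three zeros in $I$, and $I$ contains at most one tangent $\sigma$-arc.
\end{proof}

\begin{lem}\label{singular}
An open interval $I$ on which $\phi\equiv0$ contains at most two switchings.
\end{lem}

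\begin{proof}
On $I$ we have $a+ub=0$ almost everywhere, and so $|a|\leq|b|$ everywhere. Near a time at which $b\neq0$, the lift solves the smooth equation obtained by putting $u=-a/b$. So $a=b=0$ at every switching in $I$, and we may assume that $a=b=0$ at $\lambda_*$.

Suppose that, at $\lambda_*$, the polynomial $Q$ has no multiple root in $[-1,1]$. Then the segment $\{(\gamma_0+u\gamma_1,\gamma_1+u\gamma_2):|u|\leq1\}$ does not contain the origin. By (\ref{chain}), some linear combination of $a$ and $b$ is strictly monotone. So there is at most one switching in $I$.

Otherwise, by (N2), the multiple root $\kappa$ lies in $(-1,1)$ and $\gamma_2\neq0$. Define the following functions on $U$:
\[
\hat\kappa=-\gamma_1/\gamma_2,\qquad\hat a=a+\hat\kappa b,\qquad m=Q(\hat\kappa)+kb .
\]
The constant $k$ is chosen so that $\vec gm=0$ at $\lambda_*$, which is possible since $\vec gb=\gamma_2$. At $\lambda_*$ we have $Q'(\kappa)=0$ and $\vec F_\kappa b=0$. Hence $\vec F_um=\vec F_\kappa m=\vec F_\kappa^4\phi\neq0$ there, for every $u$. So $m(t)$ is monotone, with $|\dot m|\geq c$. On $I$, it follows from (\ref{chain}) and $a+ub=0$ that
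\begin{equation}\label{fold}
\frac{d\hat a}{dt}=m+O(|b|),\qquad b\dot b=-\gamma_2\hat a .
\end{equation}

Let $J\subset I$ be an interval of length $\ell>0$ whose endpoints are switchings, and suppose that $m$ does not change sign on $J$. Let $\beta=\max_J|b|$. Since $\hat a$ vanishes at both endpoints, the first equation in (\ref{fold}) gives $\int_J|m|\leq C\ell\beta$, and then $|\hat a|\leq C\ell\beta$ on $J$. The second equation gives $\beta^2\leq C\ell^2\beta$. Therefore
\[
c\ell^2/2\leq\int_J|m|\leq C\ell^3,
\]
which is impossible for small $T$. So the only zero of $m$ lies strictly between any two switchings in $I$, and there are at most two of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
By Lemma \ref{arcs}, there are boundedly many arcs. The trajectory is smooth inside each of them. Their complement in $(0,T)$ consists of boundedly many open intervals. On each of these $\phi\equiv0$, and Lemma \ref{singular} applies.
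\end{proof}

\section{Generic Systems in Dimension Three}

We need the following conditions at a point $q$ of a three-dimensional manifold.
\begin{enumerate}
\item[(G1)] Every nonzero covector over $q$ is nondegenerate.
\item[(G2)] If $f\wedge g=0$ at $q$, then $g$, $[f,g]$, $[f,[f,g]]$, $[g,[f,g]]$ span $T_qM$.
\item[(G3)] If $F_\sigma(q)=0$, then the eigenvalues of $DF_\sigma(q)$ are simple, and two of them have the same real part only if they are complex conjugate.
\end{enumerate}
They depend only on the $5$-jet of $(f,g)$ at $q$, and not on the choice of coordinates. The case $d=2$ of the next lemma will be used in Section 6.

\begin{lem}\label{codim}
Let $d=2$ or $3$. Consider the $5$-jets at the origin of pairs of vector fields on $\Real^3$ which depend only on the first $d$ coordinates. The jets which violate one of (G1), (G2), (G3) form a semialgebraic set of codimension at least $d+1$.
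\end{lem}

\begin{proof}
The set is semialgebraic by the Tarski--Seidenberg theorem. For a vector field $X$, let $\bar X$ be the projection of $X(0)$ to $\Real^d$. The unit covectors form a two-dimensional sphere. So a condition which has codimension six for each fixed covector contributes a set of jets of codimension at least four.

We begin with (N1), and use the jets of $F_\sigma$ and $g$ as independent variables. The vector $\ad_{F_\sigma}^kg$ equals $D^kg(\bar F_\sigma,\dots,\bar F_\sigma)$ plus terms which contain only lower derivatives of $g$. If $\bar F_\sigma\neq0$, the failure of (N1) therefore consists of six independent equations. The condition $\bar F_\sigma=0$ has codimension $d$. If it holds, then $\ad_{F_\sigma}^kg=(-A)^kg$ at the origin, where $A=DF_\sigma(0)$. So (N1) can fail only if $\det(g,Ag,A^2g)=0$. This is a nontrivial equation, as one sees from $g=\partial_1$ and $F_\sigma=x_1\partial_2+x_2\partial_3$.

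Next, let $\bar f\wedge\bar g\neq0$. The function $\vec F_{\kappa_1}\cdots\vec F_{\kappa_r}\psi$ equals
\[
-\langle\lambda,D^{r+1}f(\bar F_{\kappa_1},\dots,\bar F_{\kappa_r},\bar g)\rangle
\]
plus terms which contain only lower derivatives of $f$. So, for fixed $\lambda$, the seven functions (\ref{seven}) define a submersion on this set of jets. Also, for a given $3$-jet and a given $\kappa$, the equation $\vec F_\kappa^4\phi=0$ is a nontrivial condition on $D^4f$. A failure of (N2) requires the four equations $\phi=\psi=a=b=0$. In addition, it requires either two equations on $(\gamma_0,\gamma_1,\gamma_2)$, or one such equation together with $\vec F_\kappa^4\phi=0$, where $\kappa$ is $\pm1$ or the unique multiple root. This is codimension six.

Now let $\bar f\wedge\bar g=0$. We show that the four vectors in (G2) span $\Real^3$ outside a set of codimension $d+1$. This gives (G2) and makes (N2) vacuous. The linear subspace $\bar g=0$ has codimension $d$. It contains the jet of
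\[
f=\partial_1,\qquad g=\tfrac12x_1^2\partial_1+x_1\partial_2+x_2\partial_3,
\]
for which the four vectors span. So they span outside a proper algebraic subset of this subspace. If $\bar g\neq0$, then $\bar F_\kappa=0$ for a unique real $\kappa$, and these jets have codimension $d-1$. With $A=DF_\kappa(0)$, the four vectors have the same span as $g$, $Ag$, $A^2g$, $[g,[f,g]]$. The last vector can be changed freely through $D^2f$. If they do not span, then either $g\wedge Ag=0$, or $g\wedge Ag\neq0$ and
\[
\det(g,Ag,A^2g)=\det(g,Ag,[g,[f,g]])=0 .
\]
Each alternative adds two to the codimension.

Finally, $F_\sigma(0)=0$ has codimension three. This settles (G3) for $d=2$. For $d=3$, its failure imposes one more equation on $DF_\sigma(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
The closure of a semialgebraic set has the same dimension as the set. By Lemma \ref{codim} and Thom's transversality theorem, (G1)--(G3) hold at all points of $M$ for an open and dense set of pairs. For such a pair, part (1) follows from Theorem \ref{general}.

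For part (2) we must also consider trajectories which stay near a point for a long time. Suppose that $\sw(q_*)=\infty$. Then there are time-optimal trajectories $q_j:[0,T_j]\to M$ which converge uniformly to the point $q_*$ and whose numbers of switchings tend to infinity. By part (1), $T_j\to\infty$. Let $u_j$ be their controls and $\lambda_j$ the lifts given by Proposition \ref{second}.

Let $t_j\in[1,T_j-1]$. Any weak limit $\bar u$ of $u_j(t_j+\cdot)$ satisfies $F_{\bar u(t)}(q_*)=0$ almost everywhere. By (G2), $f$ and $g$ do not both vanish at $q_*$. So $\bar u$ is a constant $\kappa\in[-1,1]$ which is determined by $q_*$. Along a subsequence, $\lambda_j(t_j+\cdot)/|\lambda_j(t_j)|$ converges locally uniformly to a solution of
\begin{equation}\label{linear}
\dot p=-pA,\qquad A=DF_\kappa(q_*),
\end{equation}
and $\kappa\phi=|\phi|$ along this solution.

Assume that $|\kappa|<1$. Then $\phi=\psi=a_\kappa=0$ along every such limit, and $b\neq0$ by (G2). So, for large $j$, on the whole of $[1,T_j-1]$ the function $b$ has constant sign, $|b|\geq c|\lambda_j|$, and $a_\sigma=(\sigma-\kappa+o(1))b$.

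If $b>0$, then $\sigma a_\sigma>0$, and by (\ref{own}) this interval contains no arc. Since $b\neq0$, there are at most two switchings inside it. By part (1), the total number of switchings is then bounded, which is a contradiction. If $b<0$, then $a_{-1}\geq c|\lambda_j|$. Fix a small $\tau>0$. The functions $v_{\pm1}$ converge weakly to the positive constants $(1\pm\kappa)/2$. So, for large $j$, the interval $[1,1+\tau]$ contains eight disjoint intervals $J$ of length at least $\tau/20$, with endpoints in the support of $v_{-1}dt$, such that $\int_Jv_1a_{-1}\geq c|\lambda_j(1)||J|$. This contradicts Proposition \ref{second}.

Assume now that $|\kappa|=1$. By part (1) and compactness of the sphere, along a subsequence we can choose switchings $s_j<t_j$ with the following properties. The numbers $s_j$, $t_j-s_j$ and $T_j-t_j$ tend to infinity, and the directions of $\lambda_j(s_j)$ and $\lambda_j(t_j)$ converge to the same unit covector $\bar p$.

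We claim that $\bar p$ lies in a spectral subspace of (\ref{linear}) which belongs to eigenvalues with a single real part. If not, there is an invariant splitting $E_1\oplus E_2$, with smaller growth rates on $E_1$ than on $E_2$, in which both components of $\bar p$ are nonzero. In suitable norms, the time-one map of (\ref{linear}) multiplies the ratio $\rho$ of the norms of these two components by at most some $\theta<1$. The maps which advance the linear equation for $\lambda_j$ by a time at most one converge to those of (\ref{linear}), uniformly in the starting time. So $\rho(t+1)\leq\theta\rho(t)+o(1)$ along $\lambda_j$, as long as $\rho$ stays bounded. Iterating from $s_j$ gives $\rho(t_j)\to0$. This is impossible, and the claim follows.

By (G3), along the solution of (\ref{linear}) through $\bar p$, the function $\phi$ has the form $\alpha e^{\mu t}$ or $\alpha e^{\mu t}\cos(\omega t+\omega_0)$ with $\omega\neq0$. It vanishes at $t=0$, because the $s_j$ are switchings, and it does not change sign on $\Real$. So it vanishes identically. This contradicts (N1) at $\bar p$.
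\end{proof}

\section{Optimal Control Costs and Calibrated Curves}

We now return to the costs considered in \cite{AgLe}, but with a bounded input. Let $M$ be a closed surface and let $L_0,L_1$ be smooth functions on it. Define
\[
c_T(x,y)=\inf\int_0^T\big(L_0(q(t))+u(t)L_1(q(t))\big)\,dt,
\]
where $q(\cdot)$ ranges over the trajectories of (\ref{system}) from $x$ to $y$.

\begin{thm}\label{surface}
For every $(f,g,L_0,L_1)$ in a $C^\infty$-open and dense set, there is a constant $C$ such that each minimizer for $c_T(x,y)$ has at most $C(1+T)$ switchings, for all $x$, $y$ and $T$.
\end{thm}

\begin{proof}
Consider the vector fields $f+L_0\partial_z$ and $g+L_1\partial_z$ on $M\times\Real$. By the case $d=2$ of Lemma \ref{codim} and the transversality theorem, they satisfy (G1) everywhere for an open and dense set of data. A minimizer, together with its running cost, is a boundary trajectory of this system, because no smaller value of $z$ can be reached over $y$ in time $T$. The system is invariant under translations in $z$. So Theorem \ref{general}, with $K=M\times[-1,1]$, applies to every sufficiently short piece of the minimizer.
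\end{proof}

Let $h$ be a constant, and let $w$ be a function on $M$ such that $w(y)-w(x)\leq c_T(x,y)-hT$ for all $x$, $y$ and $T$. This holds for any fixed point of the Lax--Oleinik semigroup with additive constant $h$. A trajectory is \emph{calibrated} if its cost on each interval $[s,t]$ equals $w(q(t))-w(q(s))+h(t-s)$. It is then a minimizer on each such interval, and Theorem \ref{surface} gives the following.

\begin{cor}
For generic data as in Theorem \ref{surface}, every calibrated trajectory has at most $C(1+T)$ switchings in any open time interval of length $T$. The constant $C$ does not depend on $w$, on $h$, or on the trajectory.
\end{cor}

\end{document}
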